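\documentclass[11pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Hcal}{\mathscr{H}}
\newcommand{\Fcal}{\mathscr{F}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\hbf}{\mathbf{h}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\old}{\mathrm{old}}
\newcommand{\new}{\mathrm{new}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Level lowering modulo prime powers in all weights and residue characteristics}
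\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F33; Secondary: 11F80, 11G18}
\keywords{Level lowering, congruences of modular forms, Mazur's principle, modular Jacobians, diamond operators}

\begin{abstract} Let $p$ be a prime not dividing $M$. We show that, away from $p$-torsion and from Eisenstein ideals, the part of the torsion cohomology of a modular curve of level $pM$ on which the Galois representation is unramified at $p$ is exactly the $p$-old part. We give three consequences. The first is that Ribet's level lowering theorem holds modulo every power of a prime $\lambda$ above $\ell\ne p$, in every weight $k\ge 2$, for all newforms whose residual representation is absolutely irreducible. We allow $\ell=2$, and there is no Taylor--Wiles hypothesis and no local condition at $\ell$. The second is that non-Eisenstein Galois submodules of a modular Jacobian which are unramified at $p$ lie in the $p$-old subvariety. The third is that raising the level does not change multiplicities modulo $\lambda$. Our argument uses neither Shimura curves nor patching.
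\end{abstract}

\maketitle

\section{Introduction}

In this article we extend Ribet's level lowering theorem from congruences modulo a prime to congruences modulo an arbitrary prime power, assuming nothing about the residual representation beyond its absolute irreducibility. This comes from a description of the torsion cohomology of modular curves, which also gives information on modular Jacobians and on multiplicities. That description takes some notation, so we present its consequences first.

\subsection{Congruences with forms of lower level} Fix a prime $\ell$ and an integer $k\ge 2$. Let $\Ocal$ be the ring of integers of a finite extension $K$ of $\Q_\ell$, with maximal ideal $\lambda$ and residue field $\F$. A newform $f=\sum a_m(f)q^m$ of weight $k$ and level $N$ with coefficients in $\Ocal$ has an associated representation
$$
\rho_f:G_\Q\to \GL_2(\Ocal).
$$
Suppose that its reduction $\bar\rho_f$ modulo $\lambda$ is absolutely irreducible. Serre \cite{Serre87} predicted that if $\bar\rho_f$ is unramified at a prime $p\ne \ell$ exactly dividing $N$, then $f$ is congruent modulo $\lambda$ to an eigenform of level $N/p$. In weight $2$ this was proved by Mazur when $p\not\equiv 1\bmod \ell$, and the congruence condition was removed for odd $\ell$ by Ribet \cite{Ribet90, Ribet94}. See Diamond \cite{Diamond} for higher weights and Buzzard \cite{Buzzard} for $\ell=2$.

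The same question can be asked modulo $\lambda^n$. A system of Hecke eigenvalues modulo $\lambda^n$ need not lift to characteristic zero, so one looks for the following kind of object, called a weak eigenform in \cite{CKW}. An \emph{eigenform modulo $\lambda^n$} of weight $k$ and level $M$ is a cusp form $g\in S_k(\Gamma_1(M),\Ocal)$ such that
$$
a_1(g)\equiv 1 \bmod \lambda^n\quad\mbox{ and }\quad T_mg\equiv a_m(g)g \bmod \lambda^n\quad\mbox{ for all }m\ge 1.
$$

Level lowering modulo $\lambda^n$ has been studied by Dieulefait--Taix\'es \cite{DieulefaitTaixes}, by Dahmen--Yazdani \cite{DahmenYazdani}, who applied it to twisted Fermat equations, and by Camporino--Pacetti \cite{CamporinoPacetti}. The problem is surveyed by Tsaknias and Wiese \cite{TsakniasWiese}. A closely related question on congruence numbers was raised by Pollack and Weston \cite{PollackWeston}; see also B\"ockle--Khare--Manning \cite{BKM}.

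As far as we know, the earlier results come from two sources. One is Mazur's principle, which works modulo $\lambda^n$ (see \cite{PollackWeston, Thorne}) but in general loses a factor $p-1$. Dotto and Thorne \cite{DottoThorne} have recently developed a version of it for use in automorphy lifting, allowing reducible residual representations and $p\equiv 1\bmod \ell$. The other source is the Taylor--Wiles method \cite{TaylorWiles}. It treats all $p$, but the resulting theorems assume that $\ell$ is odd, that the image of $\bar\rho_f$ is large enough, and that the weight and the level at $\ell$ are restricted. An identification of a deformation ring with a Hecke algebra after inverting $\ell$ does not suffice to remove these restrictions, because a representation modulo $\lambda^n$ can detect torsion in the deformation ring. We prove that none of them is necessary.

\begin{theorem}[Level lowering modulo prime powers]\label{ThmLowering} Let $f$ be a newform of weight $k\ge 2$, level $N$ and any character, with coefficients in $\Ocal$ and with $\bar\rho_f$ absolutely irreducible. Write $N=DM$ with $D$ squarefree and coprime to $\ell M$. For every $n\ge 1$ the following are equivalent:
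\begin{itemize}
\item[(a)] The representation $\rho_f\bmod \lambda^n$ is unramified at the primes dividing $D$.
\item[(b)] There is an eigenform $g$ modulo $\lambda^n$ of weight $k$ and level $M$ such that
$$
a_m(g)\equiv a_m(f)\bmod \lambda^n\quad\mbox{ for all $m$ coprime to $D$}.
$$
\end{itemize}
If $\ell\ge 5$ and $f$ has trivial character, then $g$ can be taken in $S_k(\Gamma_0(M),\Ocal)$.
\end{theorem}

The requirement that the primes to be removed divide $N$ only once is automatic when $\lambda^n\subseteq 2\ell\Ocal$. Indeed, the eigenvalues of inertia at $p\ne\ell$ are roots of unity, and a root of unity congruent to $1$ modulo $2\ell$ equals $1$. So inertia is unipotent and $p^2\nmid N$ by \cite{Carayol86}.

For elliptic curves we obtain the next statement.

\begin{theorem}[Level lowering for elliptic curves]\label{ThmElliptic} Let $E$ be an elliptic curve over $\Q$ with conductor $N$ and minimal discriminant $\Delta_E$. Let $\ell$ be any prime such that $E[\ell]$ is absolutely irreducible, and let $n\ge 1$. Let $D$ be the product of the primes $p\ne\ell$ of multiplicative reduction with $\ell^n\mid v_p(\Delta_E)$. Then there is an eigenform $g$ modulo $\ell^n$ of weight $2$ and level $N/D$ with $a_m(g)\equiv a_m(E)\bmod \ell^n$ for all $m$ coprime to $D$.
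\end{theorem}

\subsection{Modular Jacobians} By a \emph{group of level $M$} we mean a group $\Gamma$ with $\Gamma_1(M)\subseteq \Gamma\subseteq \Gamma_0(M)$. We call it \emph{small} if $\Gamma\subseteq \Gamma_1(r)$ for some divisor $r\ge 5$ of $M$. We call it \emph{admissible} if it is small or if $\ell\ge 5$. For a prime $p\nmid M$ we put
$$
\Gamma_{0,p}=\Gamma\cap\Gamma_0(p)\quad\mbox{ and }\quad \Gamma_{1,p}=\Gamma\cap\Gamma_1(p).
$$

Let $J(\Gamma)$ be the Jacobian of the modular curve of $\Gamma$. The $p$-old subvariety of $J(\Gamma_{0,p})$ is the image of $J(\Gamma)^2$ under the degeneracy maps. It has good reduction at $p$, so its torsion of order prime to $p$ is unramified at $p$. Away from Eisenstein phenomena there is a converse.

\begin{theorem}[Unramified torsion is old]\label{ThmJacobian} Let $\Gamma$ be an admissible group of level $M$ and let $p\nmid \ell M$ be a prime. Let $G$ be a finite $G_\Q$-stable subgroup of $J(\Gamma_{0,p})[\ell^\infty]$ having no Jordan--H\"older factor on which $G_\Q$ acts through an abelian quotient. If $G$ is unramified at $p$, then $G$ is contained in the $p$-old subvariety.
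\end{theorem}

In particular, this applies to $J_0(pM)$ for all $\ell\ge 5$ different from $p$, whatever the power of $\ell$ in $M$.

\subsection{Multiplicities} Let $\hbf(\Gamma)$ be the $\Ocal$-algebra generated by all the Hecke operators $T_m$ on $S_k(\Gamma,\Ocal)$. A \emph{system of eigenvalues} for $\Gamma$ is an $\Ocal$-algebra morphism $\theta:\hbf(\Gamma)\to\F$. When its Galois representation is absolutely irreducible, its \emph{multiplicity} $\mu(\theta)$ is half the dimension of the $\theta$-eigenspace of $H^1(\Gamma,\Sym^{k-2}\F^2)$. In weight $2$ this is the usual multiplicity in the Jacobian, which can be larger than $1$.

\begin{theorem}[Multiplicities under level raising]\label{ThmMult} Let $\Gamma$ be an admissible group of level $M$ and let $p\nmid \ell M$ be a prime. Let $\theta'$ be a system of eigenvalues for $\Gamma_{0,p}$ whose Galois representation is absolutely irreducible and unramified at $p$. Then there is a system of eigenvalues $\theta$ for $\Gamma$ with $\theta(T_m)=\theta'(T_m)$ whenever $p\nmid m$, and
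$$
\mu(\theta')=\mu(\theta).
$$
\end{theorem}

\subsection{Torsion cohomology of modular curves}\label{SecMainStatement} Let $S$ be a finite set of primes containing $\ell$ and the primes dividing the levels under consideration. Let $\T^S$ be the polynomial ring over $\Ocal$ in the variables $T_r$ and $S_r$ for primes $r\notin S$, where $S_r$ acts on modular forms as $r^{k-1}\langle r\rangle$. Fix an absolutely irreducible representation $\bar\rho:G_\Q\to\GL_2(\F)$ unramified outside $S$. Let $\mfrak$ be the kernel of the map $\T^S\to\F$ that sends $T_r$ and $S_r$ to the trace and the determinant of $\bar\rho(\Frob_r)$.

We write $\T(\Gamma)$ for the localization at $\mfrak$ of the image of $\T^S$ in $\hbf(\Gamma)$. By Carayol \cite{Carayol94} there is a representation
$$
\rho:G_\Q\to \GL_2(\T(\Gamma)),
$$
unique up to conjugation, which is unramified outside $S$ and satisfies $\tr\rho(\Frob_r)=T_r$ and $\det\rho(\Frob_r)=S_r$. For a prime $p$ with inertia group $I_p$, let $\afrak_p$ be the ideal generated by the entries of $\rho(\tau)-1$ for $\tau\in I_p$. It is the smallest ideal modulo which $\rho$ is unramified at $p$. Finally, put
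$$
L=\Sym^{k-2}\Ocal^2\quad\mbox{ and }\quad \Hcal(\Gamma)=H^1(\Gamma, L\otimes K/\Ocal)_\mfrak.
$$
For admissible $\Gamma$ this is a $\T(\Gamma)$-module. All the previous statements follow from the next one, which is our main theorem.

\begin{theorem}[Unramified classes are old]\label{ThmMain} Let $\Gamma$ be an admissible group of level $M$, let $p\nmid \ell M$ be a prime, and let $\Gamma'$ be $\Gamma_{0,p}$ or $\Gamma_{1,p}$. The two degeneracy maps induce an isomorphism
$$
\pi:\Hcal(\Gamma)^2\xrightarrow{\ \sim\ } \{c\in \Hcal(\Gamma') : \afrak_p\, c=0\}.
$$
\end{theorem}

Injectivity is Ihara's lemma, so the content of the theorem is the description of the image. We do not treat $p=\ell$, where the condition of being unramified should be replaced by that of being finite flat; see \cite{CalegariEmerton} for a result of that type.

\subsection{About the proofs} The geometric input is the classical fact that the component group at $p$ is Eisenstein \cite{Ribet90}. For us this means that the monodromy operator at $p$ has torsion-free cokernel (Lemma \ref{LemmaMonodromy}). It implies rather quickly that if $c$ is killed by $\afrak_p$ then $(p-1)c$ is old, which is a form of Mazur's principle. The whole difficulty is to remove the factor $p-1$. Ribet gets around it by exchanging $p$ with an auxiliary prime on a Shimura curve.

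We stay at the prime $p$ and use that $p-1$ is the order of the group $\Delta$ of diamond operators at $p$. At level $\Gamma_{1,p}$, local-global compatibility gives an identity between Frobenius, monodromy and a generator $\delta$ of $\Delta$ (Lemma \ref{LemmaIdentity}). The cohomology at this level has no Tate cohomology for $\Delta$, and this allows us to divide the identity by $\delta-1$. It turns out that the class produced by Mazur's principle is, up to an old class, the norm of a $\Delta$-invariant class. Hence it is divisible by $p-1$.

The idea of extracting information at level $\Gamma_0(p)$ from a derivative with respect to the diamond operators is due to de Shalit \cite{deShalit}. He used it, as a tame analogue of the method of Greenberg--Stevens \cite{GreenbergStevens}, to study the Mazur--Tate conjecture in prime conductor. It was developed further by Lecouturier \cite{Lecouturier}. The freeness of cohomology over the ring of diamond operators is also a basic ingredient of \cite{TaylorWiles}. All the material in Section \ref{SecPrelim} is essentially known, and the new argument is in Section \ref{SecMain}.

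No level lowering theorem or modularity lifting theorem enters the proof of Theorem \ref{ThmMain}. In Theorem \ref{ThmLowering} we quote Serre's conjecture once, and only to dismiss the case in which both $\ell\le 3$ and $M\le 4$.

\subsection{Notation} We fix an isomorphism $\overline{K}\simeq\C$ and a generator $\varpi$ of $\lambda$. Frobenius elements are arithmetic. We write $U$ for the operator $T_p$ at a level divisible by $p$. The map $\pi$ is normalized to correspond to $(g_1,g_2)\mapsto g_1(z)+g_2(pz)$ on modular forms, and it commutes with $T_m$ when $p\nmid m$. If $X$ is a module over a commutative ring $R$, then $M_2(X)$ is the set of $2\times 2$ matrices with entries in $X$. Such a matrix has a trace in $X$, and it can be multiplied on the right by an element of $M_2(R)$.

\section{Preliminaries}\label{SecPrelim}

In this section $\Gamma$ is an admissible group of level $M$ and $p\nmid \ell M$ is a prime. Note that $\Gamma_{0,p}$ and $\Gamma_{1,p}$ are admissible too. We put
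$$
H(\Gamma)=H^1(\Gamma,L)_\mfrak\quad\mbox{ and }\quad V(\Gamma)=H(\Gamma)\otimes_\Ocal K.
$$
If a $\T^S$-module is finitely generated over $\Ocal$, we regard its localization at $\mfrak$ as a direct summand of it.

\subsection{Eisenstein classes}

\begin{lemma}\label{LemmaEis} Let $i\in\{0,1\}$ and $c\in H^i(\Gamma,L/\lambda L)_\mfrak$. If $c$ is inflated from $\Gamma/\Gamma(m)$ for some multiple $m$ of $\ell M$, then $c=0$. In particular, $H^0(\Gamma,L/\lambda L)_\mfrak=0$.
\end{lemma}
\begin{proof} Let $r\notin S$ be a prime with $r\equiv 1\bmod m$. The $r+1$ coset representatives that define $T_r$ can be chosen congruent to the identity modulo $m$. Hence $T_rc=(r+1)c=2c$, and also $S_rc=c$. If $c\ne 0$, then $T_r-2$ and $S_r-1$ belong to $\mfrak$ for all such $r$. By Chebotarev's theorem, the normal subgroup $\bar\rho(G_{\Q(\zeta_m)})$ of the image of $\bar\rho$ is unipotent. Its fixed space is non-zero and $G_\Q$-stable, so this subgroup is trivial. Then $\bar\rho$ has abelian image, contrary to absolute irreducibility.
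\end{proof}

An admissible group has a free subgroup of index prime to $\ell$, so $H^2(\Gamma,X)=0$ for every $\Ocal[\Gamma]$-module $X$. Together with Lemma \ref{LemmaEis} and the long exact sequences of cohomology, this shows that $H(\Gamma)$ is a free $\Ocal$-module of finite rank and that
\begin{equation}\label{EqnTorsion}
\Hcal(\Gamma)=V(\Gamma)/H(\Gamma),\qquad \Hcal(\Gamma)[\lambda]\simeq H^1(\Gamma,L/\lambda L)_\mfrak.
\end{equation}

Eisenstein series do not contribute to $V(\Gamma)$ because $\bar\rho$ is absolutely irreducible. So, by the Eichler--Shimura isomorphism (see \cite{DiamondIm}), the algebra $\hbf(\Gamma)_\mfrak$ acts faithfully on $H(\Gamma)$, and
\begin{equation}\label{EqnSpectral}
V(\Gamma)\otimes_K\overline{K}=\bigoplus_h V_h.
\end{equation}
Here $h$ runs over the newforms of level dividing $M$ that contribute to $S_k(\Gamma)$ and have residual representation $\bar\rho$. The ring $\T^S$ acts on $V_h$ by the eigenvalues of $h$. Since $H(\Gamma)$ is torsion-free, an identity between Hecke operators can be checked on each $V_h$. We also see that enlarging $S$ does not change $H(\Gamma)$ or the action of the entries of $\rho$ on it.

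\subsection{Changing the level} The next lemma is due to Ihara and Ribet \cite{Ribet84}. We recall its proof to make clear that it needs no condition on $k$ or on the power of $\ell$ in $M$.

\begin{lemma}[Ihara's lemma]\label{LemmaIhara} The map $\pi:\Hcal(\Gamma)^2\to\Hcal(\Gamma_{0,p})$ is injective.
\end{lemma}
\begin{proof} By \eqref{EqnTorsion} it suffices to prove this with coefficients in $L/\lambda L$. Let $\eta=\diag(p,1)$, which acts invertibly on $L$. Let $\widetilde\Gamma\subseteq\SL_2(\Z[1/p])$ be defined by the same congruences modulo $M$ as $\Gamma$. It is the amalgam of $\Gamma$ and $\eta^{-1}\Gamma\eta$ along $\Gamma_{0,p}$, see Section II.1.4 of \cite{SerreTrees}. By the Mayer--Vietoris sequence, the two components of an element of the kernel of $\pi$ come from a class in $H^1(\widetilde\Gamma,L/\lambda L)$. A cocycle with values in a finite module vanishes on a subgroup of finite index. By the congruence subgroup property for $\SL_2(\Z[1/p])$ \cite{Serre70}, it vanishes on a principal congruence subgroup. So both components are zero by Lemma \ref{LemmaEis}.
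\end{proof}

Write $H_i=H(\Gamma_{i,p})$ and $V_i=V(\Gamma_{i,p})$ for $i=0,1$. The group
$$
\Delta=\Gamma_{0,p}/\Gamma_{1,p}\simeq (\Z/p\Z)^\times
$$
acts on $H_1$ by diamond operators. Let $\nu$ be the sum of its elements.

\begin{lemma}[Diamond operators]\label{LemmaDiamond} Restriction identifies $H_0$ with a submodule of $H_1$, compatibly with $\T^S$ and $U$. For every generator $\delta$ of $\Delta$ we have, inside $H_1$,
$$
\ker(\delta-1)=H_0=\nu H_1\quad\mbox{ and }\quad \ker \nu=(\delta-1)H_1.
$$
\end{lemma}
\begin{proof} Restriction commutes with the Hecke operators. It is injective modulo $\lambda$ by Lemma \ref{LemmaEis}, since a class in its kernel is inflated from $\Delta$. So $H_0$ is a saturated submodule of $H_1$. As $V_0=V_1^\Delta$, we get $H_0=H_1^\Delta$.

Since $H^2(\Gamma_{0,p},-)$ vanishes, the functor $H^1(\Gamma_{0,p},-)$ is right exact. Apply it to
$$
L\otimes\Ocal[\Delta]\xrightarrow{\ \delta-1\ }L\otimes\Ocal[\Delta]\longrightarrow L\longrightarrow 0
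$$
and use Shapiro's lemma. After localizing at $\mfrak$, we find that corestriction induces an isomorphism $H_1/(\delta-1)H_1\to H_0$. Corestriction followed by restriction is $\nu$, and the remaining assertions follow.
\end{proof}

\subsection{Local Galois representations} Let $G_p$ be a decomposition group at $p$. For a unit $a$ we write $\psi_a$ for the unramified character of $G_p$ sending Frobenius to $a$. We need the following cases of the local-global compatibility theorem of Deligne, Langlands and Carayol \cite{Carayol86}. For weight $2$ they are listed in Theorem 3.1 of \cite{DDT}.

\begin{theorem}[Local-global compatibility]\label{ThmLocal} Let $h$ be a newform of weight $k$, level $N_h$ and character $\chi$. Let $p\ne \ell$ be a prime with $p^2\nmid N_h$, and put $a=a_p(h)$.
\begin{itemize}
\item[(i)] If $p\nmid N_h$, then $\rho_h$ is unramified at $p$, and $\rho_h(\Frob_p)$ has trace $a$ and determinant $\chi(p)p^{k-1}$.
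\item[(ii)] If $p\mid N_h$ and $\chi$ is unramified at $p$, then $a$ is an $\ell$-adic unit, $\rho_h$ is ramified at $p$, and over $\overline{K}$
$$
\rho_h|_{G_p}\simeq\begin{pmatrix}\psi_{pa}&*\\ 0&\psi_a\end{pmatrix}.
$$
\item[(iii)] If $\chi$ is ramified at $p$, then $a$ is an $\ell$-adic unit, and $\rho_h|_{G_p}\simeq (\psi_a^{-1}\det\rho_h)\oplus\psi_a$ over $\overline{K}$.
\end{itemize}
\end{theorem}

Accordingly, we speak of newforms of type (i), (ii) and (iii).

\subsection{Monodromy} We begin with an observation of Carayol \cite{Carayol94}. Put $\T=\T(\Gamma_{0,p})$ and let $\rho^\vee$ be the inverse transpose of $\rho$.

\begin{lemma}\label{LemmaMorita} Let $X$ be a $\T[G_\Q]$-module which is free of finite rank over $\Ocal$. Suppose that for each $h$ the $h$-eigenspace of $X\otimes\overline{K}$ is a direct sum of copies of $\rho_h^\vee$. Then the action on $X$ factors through the surjection $\rho^\vee:\T[G_\Q]\to M_2(\T)$. In particular, $X\simeq W^2$ for a $\T$-module $W$, with $G_\Q$ acting on columns by $\rho^\vee$.
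\end{lemma}
\begin{proof} The map is surjective by Burnside's theorem and Nakayama's lemma. Its kernel kills $X\otimes\overline{K}$, hence $X$. Every $M_2(\T)$-module has the form $W^2$.
\end{proof}

Fix $\sigma\in I_p$ whose image is a topological generator of tame inertia, and put
$$
\Ncal=\rho(\sigma)-1.
$$
In weight $2$ the next lemma amounts to the Eisenstein property of the component group \cite{Ribet90}. For higher weights, compare with Jarvis \cite{Jarvis} and Rajaei \cite{Rajaei}.

\begin{lemma}[Monodromy has saturated image]\label{LemmaMonodromy} Let $z\in V_0^2$ be a row vector with $z\Ncal\in H_0^2$. Then there is a row vector $z'\in H_0^2$ with $z'\Ncal=z\Ncal$.
\end{lemma}
\begin{proof} We may assume that $\Gamma$ is small. Otherwise $\ell\ge 5$, and we choose a prime $r\nmid 6pM$ with $r\equiv 2\bmod \ell$ and add it to $S$. The subgroup $\Gamma_{0,p}\cap\Gamma_1(r)$ has index $r^2-1$, which is prime to $\ell$. So $H_0$ is a direct summand of $H(\Gamma_{0,p}\cap\Gamma_1(r))$ as a Hecke module, and the statement passes to direct summands.

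Let $Y$ be the fine moduli scheme over $\Z_p$ of elliptic curves with a $\Gamma$-structure and a subgroup scheme of order $p$. By Deligne--Rapoport \cite{DeligneRapoport} it is regular. Its geometric special fibre $Y_s$ consists of two copies of the special fibre of the open modular curve of $\Gamma$, crossing transversally at the set $\Sigma$ of supersingular points. Let $Y_\eta$ be the geometric generic fibre. Let $\Fcal$ be the $(k-2)$-th symmetric power of the first relative cohomology, with coefficients in $\Ocal$, of the universal elliptic curve. It is a lisse sheaf on $Y$ because $\ell\ne p$, and $H^1(Y_\eta,\Fcal)=H^1(\Gamma_{0,p},L)$.

In the compactification of $Y$ the cusps lie in the smooth locus and form a divisor which is \'etale over $\Z_p$, and $\Fcal$ is tamely ramified along it. So the cusps do not contribute vanishing cycles, and Expos\'es XIII and XV of \cite{SGA7} give an exact sequence
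$$
0\longrightarrow H^1(Y_s,\Fcal)\longrightarrow H^1(Y_\eta,\Fcal)\xrightarrow{\ \alpha\ }\bigoplus_{x\in\Sigma}\Fcal_x(-1)\longrightarrow 0.
$$
It is exact on the right because $Y_s$ is an affine curve. The normalization $\widetilde Y_s$ of $Y_s$ gives a second exact sequence
$$
\bigoplus_{x\in\Sigma}\Fcal_x\xrightarrow{\ \beta\ }H^1(Y_s,\Fcal)\longrightarrow H^1(\widetilde Y_s,\Fcal)\longrightarrow 0.
$$
By the Picard--Lefschetz formula and the regularity of $Y$, the operator $\sigma-1$ on $H^1(Y_\eta,\Fcal)$ equals $\pm\beta\circ t\circ\alpha$, where $t$ is multiplication by the image of $\sigma$ in $\Z_\ell(1)$. By our choice of $\sigma$, the map $t$ is an isomorphism. Thus $\sigma-1$ and $\beta$ have the same image, and we get an exact sequence
$$
0\longrightarrow H^1(\widetilde Y_s,\Fcal)\longrightarrow H^1(Y_\eta,\Fcal)/(\sigma-1)\longrightarrow\bigoplus_{x\in\Sigma}\Fcal_x(-1)\longrightarrow 0.
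$$
It is a sequence of $\T^S$-modules, since the Hecke correspondences away from $S$ are finite \'etale over $Y$. The modular curve of $\Gamma$ has good reduction at $p$, so the first term is isomorphic to $H^1(\Gamma,L)^2$ as a $\T^S$-module. Its localization $H(\Gamma)^2$ is torsion-free, and so is the last term. Therefore $H_0/(\sigma-1)H_0$ is torsion-free.

By Deligne's construction of $\rho_h$ \cite{Deligne}, Lemma \ref{LemmaMorita} applies to $H_0$. (Other conventions for the model of $Y$ change the Galois action by a character which is unramified at $p$, and this has no effect here.) So $H_0\simeq W^2$, with $\sigma^{-1}-1$ acting on columns by the transpose of $\Ncal$. Passing to rows, $W^2/W^2\Ncal$ is torsion-free. Since $H_0\simeq W\oplus W$ as a $\T$-module, $H_0^2/H_0^2\Ncal$ is torsion-free as well. This is the assertion of the lemma.
\end{proof}

\section{Unramified classes}\label{SecMain}

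This section contains the proof of Theorem \ref{ThmMain}. The notation of Section \ref{SecPrelim} remains in force.

\subsection{Setup} We take $\rho$ with values in $\GL_2(\T(\Gamma_{1,p}))$. The rings $\T(\Gamma_{0,p})$ and $\T(\Gamma)$ are quotients of $\T(\Gamma_{1,p})$, and their representations are the images of $\rho$. In particular, the ideals $\afrak_p$ at the three levels correspond to each other.

Choose a lift $\phi\in G_p$ of Frobenius and define
$$
\Phi=\rho(\phi),\qquad \Ncal=\rho(\sigma)-1,\qquad \delta=\det\rho(\sigma).
$$
The determinant of $\rho$ is the product of a power of the $\ell$-adic cyclotomic character and the character given by the diamond operators. As $\sigma$ fixes $\Q(\zeta_M)$ and generates the Galois group of $\Q(\zeta_p)$, the element $\delta$ acts on $H_1$ as a generator of $\Delta$. We also define the Hecke operator
$$
A=\tr\Phi-(2+\nu)U.
$$
All these operators commute with each other.

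We have $V_0=V^{\old}\oplus V^{\new}$, where the summands collect the newforms of type (i) and of type (ii) respectively. By the theory of newforms, $V^{\old}=\pi(V(\Gamma)^2)$. We write $v^{\new}$ for the second component of $v\in V_0$. The newforms of type (iii) only appear in $V_1$.

\subsection{Outline of the argument} A class in $\Hcal(\Gamma_{0,p})$ killed by $\afrak_p$ is represented by some $v\in V_0$ such that the matrix $v\Ncal$ is integral. To prove that the class is old we need an element of $H_0$ with the same new component as $v$. Lemma \ref{LemmaMonodromy} provides an integral matrix $Z$ with $Z\Ncal=v\Ncal$, and we will see that
$$
\tr\big(Z(\Phi-U)\big)^{\new}=(p-1)Uv^{\new}.
$$
This is enough when $\ell\nmid p-1$. In general, we lift $Z$ to level $\Gamma_{1,p}$ and form the same trace there. After subtracting a multiple of $A$, which is invisible on $V^{\new}$, this trace becomes $\Delta$-invariant. It is then the element of $H_0$ that we want, up to the invertible operator $U$.

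\subsection{An identity between Frobenius and monodromy}

\begin{lemma}\label{LemmaNew} On $V_0$ we have $\tr\Ncal=0$. On $V^{\new}$ we have
$$
\tr(\Phi-U)=(p-1)U\quad\mbox{ and }\quad A=0.
$$
Moreover, if a row vector $z\in (V^{\new})^2$ satisfies $z\Ncal=0$, then $z(\Phi-U)=0$.
\end{lemma}
\begin{proof} We check this on each $V_h$, where we are free to conjugate $\rho_h$. For type (i) we have $\Ncal=0$. Let $h$ be of type (ii). Then $U$ acts on $V_h$ as $a=a_p(h)$, and $\nu$ acts as $p-1$. By Theorem \ref{ThmLocal}, in a suitable basis
$$
\Phi-U=\begin{pmatrix}(p-1)a&b\\ 0&0\end{pmatrix}\quad\mbox{ and }\quad \Ncal=\begin{pmatrix}0&e\\ 0&0\end{pmatrix}.
$$
Here $e\ne 0$, because inertia acts non-trivially and through its tame quotient. Also $\tr\Phi=(p+1)a$, so $A=0$. Finally, $z\Ncal=0$ means that the first coordinate of $z$ vanishes, and then $z(\Phi-U)=0$.
\end{proof}

\begin{lemma}\label{LemmaIdentity} As $2\times 2$ matrices of operators on $H_1$, we have
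$$
(\delta-1)(\Phi-U)=A\,\Ncal.
$$
\end{lemma}
\begin{proof} Again it suffices to consider each $V_h$. For type (i) we have $\delta=1$ and $\Ncal=0$. For type (ii) we have $\delta=1$ and $A=0$. In both cases the two sides vanish.

Let $h$ be of type (iii). Then $U$ acts as $a=a_p(h)$. The operator $\delta$ acts as a non-trivial $(p-1)$-th root of unity, so $\nu$ acts as $0$. By Theorem \ref{ThmLocal}, in a suitable basis $\Phi=\diag(b,a)$ for some $b$, and $\Ncal=\diag(\delta-1,0)$. Hence $A=b-a$, and both sides equal $\diag((\delta-1)(b-a),0)$.
\end{proof}

\subsection{Dividing by $p-1$} We come to the central step.

\begin{lemma}\label{LemmaKey} Let $v\in V_0$ be such that the matrix $v\Ncal$ has entries in $H_0$. Then $v\in H_0+V^{\old}$.
\end{lemma}
\begin{proof} Apply Lemma \ref{LemmaMonodromy} to the rows $(v,0)$ and $(0,v)$. This gives $Z\in M_2(H_0)$ with
\begin{equation}\label{EqnZ}
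Z\Ncal=v\Ncal.
\end{equation}
The rows of $Z^{\new}-\diag(v^{\new},v^{\new})$ are killed by $\Ncal$. By Lemma \ref{LemmaNew} they are also killed by $\Phi-U$. Taking traces we obtain
\begin{equation}\label{EqnMazur}
\tr\big(Z(\Phi-U)\big)^{\new}=\tr(\Phi-U)\,v^{\new}=(p-1)Uv^{\new}.
\end{equation}

By Lemma \ref{LemmaDiamond} there is $\widetilde Z\in M_2(H_1)$ with $\nu\widetilde Z=Z$. From \eqref{EqnZ} and Lemma \ref{LemmaNew} we get
$$
\nu\tr(\widetilde Z\Ncal)=\tr(Z\Ncal)=(\tr\Ncal)\,v=0.
$$
So, again by Lemma \ref{LemmaDiamond}, there is $y\in H_1$ with
$$
\tr(\widetilde Z\Ncal)=(\delta-1)y.
$$
We define
$$
x=\tr\big(\widetilde Z(\Phi-U)\big)-Ay\in H_1.
$$
Lemma \ref{LemmaIdentity} gives
$$
(\delta-1)x=A\tr(\widetilde Z\Ncal)-A(\delta-1)y=0.
$$
Thus $x\in H_0$, and
$$
(p-1)x=\nu x=\tr\big(Z(\Phi-U)\big)-A\nu y.
$$
We project this equality to $V^{\new}$. The last term disappears, because $\nu y\in H_0$ and $A$ vanishes on $V^{\new}$. Using \eqref{EqnMazur} and cancelling $p-1$ in the $K$-vector space $V^{\new}$, we find
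$$
x^{\new}=Uv^{\new}.
$$

Let $\Lambda$ be the projection of $H_0$ to $V^{\new}$. It is a $U$-stable lattice. The eigenvalues of $U$ on $V^{\new}$ are units, so $U$ is an automorphism of $\Lambda$. Therefore $v^{\new}=U^{-1}x^{\new}$ belongs to $\Lambda$, as required.
\end{proof}

\subsection{Conclusion of the proof} By Lemma \ref{LemmaDiamond}, $H_0$ is saturated in $H_1$. So $\Hcal(\Gamma_{0,p})$ embeds in $\Hcal(\Gamma_{1,p})$, and $\pi$ is injective at both levels by Lemma \ref{LemmaIhara}. Only newforms of type (i) contribute to $V(\Gamma)$, so the image of $\pi$ is killed by $\afrak_p$.

Conversely, let $c\in\Hcal(\Gamma_{1,p})$ be killed by $\afrak_p$ and let $v\in V_1$ represent it. As $\delta-1=\det\rho(\sigma)-1$ belongs to $\afrak_p$, the element $(\delta-1)v$ lies in $H_1$. It is killed by $\nu$, so by Lemma \ref{LemmaDiamond} it equals $(\delta-1)w$ for some $w\in H_1$. Replacing $v$ by $v-w$, we may assume that $v\in V_1^\Delta=V_0$.

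The entries of $\Ncal$ belong to $\afrak_p$, so $v\Ncal$ has entries in $H_1\cap V_0=H_0$. By Lemma \ref{LemmaKey}, the class $c$ is represented by an element of $V^{\old}=\pi(V(\Gamma)^2)$. Hence $c$ is in the image of $\Hcal(\Gamma)^2$. This proves Theorem \ref{ThmMain} for $\Gamma_{1,p}$, and therefore also for $\Gamma_{0,p}$. \qed

\section{From cohomology to modular forms}

Here we deduce Theorems \ref{ThmLowering} and \ref{ThmElliptic}. We take $\bar\rho=\bar\rho_f$, and we let $S$ be the set of primes dividing $\ell N$.

The pairing $(T,g)\mapsto a_1(Tg)$ between $\hbf(\Gamma_1(M))$ and $S_k(\Gamma_1(M),\Ocal)$ is a perfect pairing of free $\Ocal$-modules, see \cite{DiamondIm}. So condition (b) is equivalent to the existence of an $\Ocal$-algebra morphism
\begin{equation}\label{EqnTheta}
\theta:\hbf(\Gamma_1(M))\to\Ocal/\lambda^n\quad\mbox{ with }\theta(T_m)=a_m(f)\bmod\lambda^n\mbox{ for all $m$ coprime to $D$}.
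\end{equation}
Note that $S_r=T_r^2-T_{r^2}$ for $r\notin S$. We will also use that a residually absolutely irreducible representation over $\Ocal/\lambda^n$ is determined by its trace, which is Th\'eor\`eme 1 of \cite{Carayol94}.

Suppose that (b) holds. Then $\theta$ induces a morphism $\T(\Gamma_1(M))\to\Ocal/\lambda^n$, and $\theta\circ\rho$ has the same trace as $\rho_f\bmod\lambda^n$. So these representations are isomorphic. The ring $\T(\Gamma_1(M))$ is reduced and $\Ocal$-flat, so its representation $\rho$ is unramified at the primes dividing $D$ by Theorem \ref{ThmLocal}(i). This gives (a).

Now suppose that (a) holds. We first observe that $\ell\ge 5$ or $M\ge 5$. If not, Serre's conjecture \cite{KhareWintenberger, Kisin} would show that a twist of $\bar\rho_f$ comes from a cusp form of level at most $4$ and weight at most $4$, and there are no such non-zero forms. So $\Gamma_1(MD')$ is admissible for every divisor $D'$ of $D$.

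Let us say that a class $c\in\Hcal(\Gamma_1(MD'))$ is \emph{good} if its annihilator in $\Ocal$ is $\lambda^n$ and
$$
T_mc=a_m(f)c\quad\mbox{ for all $m$ coprime to $D$}.
$$
There is a good class for $D'=D$. Indeed, by the Eichler--Shimura isomorphism there is an eigenvector $u\in H(\Gamma_1(N))$ with the eigenvalues of $f$ which is not divisible by $\varpi$, and we take the class of $\varpi^{-n}u$.

Let $c$ be a good class for $D'$ and let $p$ be a prime dividing $D'$. The ring $\T(\Gamma_1(MD'))$ acts on $c$ through a morphism to $\Ocal/\lambda^n$. By comparing traces, this morphism takes $\rho$ to a representation isomorphic to $\rho_f\bmod\lambda^n$. By (a) it kills $\afrak_p$. We apply Theorem \ref{ThmMain} with $\Gamma=\Gamma_1(MD'/p)$ and obtain
$$
c=\pi(c_1,c_2)\quad\mbox{ with }c_1,c_2\in\Hcal(\Gamma_1(MD'/p)).
$$
The map $\pi$ is injective and commutes with $T_m$ for $m$ coprime to $D$. So both $c_i$ satisfy $T_mc_i=a_m(f)c_i$, and at least one of them has annihilator $\lambda^n$. That one is a good class for $D'/p$.

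By induction there is a good class $c\in\Hcal(\Gamma_1(M))$. For $p\mid D$, Theorem \ref{ThmLocal}(i) shows that $T_p$ and $p^{k-1}\langle p\rangle$ act on $H(\Gamma_1(M))$ as the trace and the determinant of $\rho(\Frob_p)$. These are elements of $\T(\Gamma_1(M))$, so they act on $c$ by scalars. Thus $\Ocal c\simeq\Ocal/\lambda^n$ is stable under all of $\hbf(\Gamma_1(M))$. This gives the morphism \eqref{EqnTheta}, and (b) follows.

If $\ell\ge 5$ and $f$ has trivial character, the groups $\Gamma_0(MD')$ are admissible, and the same argument applies to them. This completes the proof of Theorem \ref{ThmLowering}. \qed

For Theorem \ref{ThmElliptic}, take $\Ocal=\Z_\ell$ and let $f$ be the newform attached to $E$ by the modularity theorem. Let $p\ne\ell$ be a prime of multiplicative reduction. By Tate's uniformization, $E[\ell^n]$ is unramified at $p$ if and only if $\ell^n\mid v_p(\Delta_E)$. So Theorem \ref{ThmLowering} applies. \qed

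\section{Jacobians and multiplicities}

\subsection{Proof of Theorem \ref{ThmJacobian}} Take $k=2$, and take $\Ocal$ large enough to contain the coefficients of all the newforms involved and for the constituents of their residual representations to be absolutely irreducible. Let $X$ be the compact modular curve of $\Gamma_{0,p}$ and let $J=J(\Gamma_{0,p})$. Then
$$
J[\ell^\infty]\otimes_{\Z_\ell}\Ocal=H^1(X_{\overline{\Q}},K/\Ocal)(1).
$$
The Tate twist affects neither Galois submodules nor ramification at $p$, and we suppress it.

Let $G'$ be the $\T^S$-module generated by $G\otimes\Ocal$. The Hecke operators are defined over $\Q$, so $G'$ is a finite sum of quotients of the Galois module $G\otimes\Ocal$. Hence it is unramified at $p$ and it has no one-dimensional Jordan--H\"older factor. It suffices to consider one non-zero localization $G'_\mfrak$ at a maximal ideal $\mfrak$ of $\T^S$.

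By the Brauer--Nesbitt theorem, the Jordan--H\"older factors of $G'_\mfrak$ are, up to twist, constituents of the residual representation attached to $\mfrak$. So that representation is absolutely irreducible, and we are in the setting of Section \ref{SecMainStatement}. As $\Gamma_{0,p}$ is admissible, $H^1(\Gamma_{0,p},\Ocal)$ is the cohomology of the open modular curve. Its quotient by $H^1(X,\Ocal)$ is torsion-free and Eisenstein. Therefore $H^1(X,\Ocal)_\mfrak=H_0$ and $G'_\mfrak\subseteq\Hcal(\Gamma_{0,p})$.

By Lemma \ref{LemmaMorita}, $G'_\mfrak$ is a module over $M_2(\T(\Gamma_{0,p}))$. Its annihilator is a two-sided ideal containing $\rho^\vee(\tau)-1$ for every $\tau\in I_p$, so it contains $M_2(\afrak_p)$. By Theorem \ref{ThmMain}, $G'_\mfrak$ lies in the image of $\Hcal(\Gamma)^2$, that is, it comes from $J(\Gamma)[\ell^\infty]^2\otimes\Ocal$. Since $\Ocal$ is faithfully flat over $\Z_\ell$, the group $G$ is contained in the $p$-old subvariety. \qed

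\subsection{Proof of Theorem \ref{ThmMult}} Let $\bar\rho$ be the representation attached to $\theta'$. Let
$$
B\subseteq\Hcal(\Gamma)[\lambda]\quad\mbox{ and }\quad B'\subseteq\Hcal(\Gamma_{0,p})[\lambda]
$$
be the subspaces on which $T_m$ acts as $\theta'(T_m)$ for all $m$ coprime to $p$. Since $\bar\rho$ is unramified at $p$, the space $B'$ is killed by $\afrak_p$. By Theorem \ref{ThmMain}, $\pi$ induces an isomorphism $B^2\to B'$. The $\theta'$-eigenspace in $B'$ is non-zero because $\hbf(\Gamma_{0,p})_\mfrak$ acts faithfully on $H_0$. In particular $B\ne 0$.

The operators $T_p$ and $p^{k-1}\langle p\rangle$ act on $B$ as the scalars $t=\tr\bar\rho(\Frob_p)$ and $d=\det\bar\rho(\Frob_p)$. So $B$ is the eigenspace of a system of eigenvalues $\theta$ for $\Gamma$, and $\dim B=2\mu(\theta)$ by \eqref{EqnTorsion}. The action of $U$ on old forms is given by
$$
U\pi(x,y)=\pi(tx+y,-dx).
$$
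Thus $U$ acts on $B'\simeq\F^2\otimes B$ through a $2\times 2$ matrix which is not scalar. Each non-zero eigenspace of $U$ on $B'$ therefore has dimension $\dim B$. Applying this to the eigenvalue $\theta'(U)$ gives $\mu(\theta')=\mu(\theta)$. \qed

\end{document}
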